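# Dp-minimal groups are stable, valued or locally ordered

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Freiman-type theorem for dp-minimal abelian groups with arbitrary additional structure: the difference set of every nonempty definable set is commensurable with a definable subgroup or with an interval of a definable order. We deduce that every dp-minimal group is stable, valued or locally ordered. As applications, we prove Alouf's classification conjecture for dp-minimal expansions of $(\mathbb Z,+)$, answer a question of Simon and Walsberg on dp-minimal expansions of fields, and disprove Clausen's conjecture on minimal expansions of $(\mathbb Z,+)$.

## 1. Introduction

Groups and fields may carry additional structure, and "definable" allows parameters.

### Previous results

The algebraic structure of dp-minimal groups is well understood. Clausen [Cl] classified the profinite ones up to finite index, and by work of Stonestrom [St] and Wagner [Wag] every dp-minimal group is virtually nilpotent. These results do not say what additional structure such a group can carry. That question has remained open even for $(\mathbb Z,+)$, where it goes back to [ADHMS].

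Conant and Pillay [CP] showed that every proper dp-minimal expansion of $(\mathbb Z,+)$ is unstable. There are three basic families of examples:

- the usual order;
- the cyclic orders $C_\alpha$ pulled back along $n\mapsto n\alpha\in\mathbb R/\mathbb Z$, for irrational $\alpha$ [TW];
- the *generalized valuations* $v(x)=\sup\{i:x\in B_i\}$, where $\mathbb Z=B_0>B_1>\cdots$ is a strictly descending chain of subgroups ([AE] for $p$-adic valuations, [Cl] in general).

We call $v$ definable if the relation $v(x)\le v(y)$ is. Cyclic orders and valuations can have further dp-minimal expansions [Wal].

Alouf conjectured that every proper dp-minimal expansion defines a member of exactly one of the three families [A2, Conjecture 1.1]. He characterized the first two cases. Let $\mathcal Z$ be a dp-minimal expansion of $(\mathbb Z,+)$, with monster model $A$, that is not interdefinable with $(\mathbb Z,+,<)$. Then:

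- **(Z1)** $\mathcal Z$ eliminates $\exists^\infty$ [A1].
- **(Z2)** Finitely many translates of any infinite definable subset of $\mathbb Z$ cover $\mathbb Z$ [A2, Theorem 1.3].
- **(Z3)** If $A^{00}\ne A^0$, then some $C_\alpha$ is definable [A2, Theorem 1.2].

It remained to produce a valuation in all other cases.

### New results

We work in a monster model. A set is *ind-definable* if it is a small union of definable sets. Two subsets of an abelian group are *commensurable* if each is covered by finitely many translates of the other.

A *locally ordered subgroup* of an abelian group is an ind-definable subgroup $L$ with a translation-invariant total preorder whose intervals $[a,b]$ are definable. Then $H=[0,0]$ is a definable subgroup and $L/H$ is an ordered group. An interval is *long* if it meets infinitely many cosets of $H$.

**Theorem A.** *Let $X$ be a nonempty definable subset of a dp-minimal abelian group. Then $X-X$ is commensurable with a definable subgroup, or with a long interval of a locally ordered subgroup.*

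**Theorem B.** *A dp-minimal group $G$ satisfies at least one of the following.*

1. *$G$ is stable.*
2. *$G$ has an infinite uniformly definable chain of subgroups.*
3. *Some definable abelian section of $G$ has a locally ordered subgroup with a long interval. If $G$ is abelian, the section can be taken to be $G$.*

*In particular, every unstable dp-minimal group interprets an infinite linear order.*

For comparison, Simon [S3] obtains a $\bigvee$-definable linear quasi-order in any unstable NIP theory.

**Theorem C (Alouf's conjecture).** *A proper dp-minimal expansion of $(\mathbb Z,+)$ satisfies exactly one of the following.*

1. *It is interdefinable with $(\mathbb Z,+,<)$.*
2. *It defines $C_\alpha$ for some irrational $\alpha$.*
3. *It defines a generalized valuation.*

We deduce in Corollary 7.1 that [Cl, Conjecture 5.6] is false.

**Theorem D.** *A dp-minimal expansion of an algebraically closed field is strongly minimal or defines a nontrivial valuation.*

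This is the case left open in the trichotomy proposed by Simon and Walsberg [SW, §7]. With Johnson's theorem [J] and [SW, Corollary 7.29], it shows that a dp-minimal expansion of an infinite field is strongly minimal, is a weakly o-minimal expansion of a real closed field, or defines a nontrivial valuation.

### Method

We first show that $X-X$ is always an approximate subgroup. It therefore has a locally compact model in the sense of Hrushovski [Hr], which we call a scale. Every scale has dimension at most one. At a one-dimensional scale, a definable set has only finitely many singularities. Finite-boundary arguments of this kind go back to [S1, J].

A one-dimensional scale gives a definable partial order. If that order cannot be completed directly, its incomparable elements give a finer scale at which a fixed definable set has strictly more singularities. A bound independent of the scale forces this process to stop.

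## 2. Preliminaries

In Sections 2–6, $T$ is NIP, we work in a monster model of $T^{\rm eq}$, and $A$ is a $\emptyset$-definable abelian group of dp-rank at most one.

A subset of an ind-definable set $L$ is *locally definable* if it meets every definable subset of $L$ in a definable set. By compactness, if $L$ is partitioned into finitely many ind-definable sets, then each is locally definable. For $X\subseteq A$ put
$$\sqrt X=\{a\in A: ma\in X\text{ for some integer }m\ge1\}.$$

We use the following standard facts.

**(2.1)** Given mutually indiscernible sequences over $M$ and $x\in A$, we can remove one sequence so that the rest are mutually indiscernible over $Mx$ [S2, Proposition 4.17].

**(2.2)** An *$N$-grid* consists of subsets $X_1,\dots,X_N,Y_1,\dots,Y_N$ of $A$ and points $x_{ij}\in X_i\cap Y_j$ such that $x_{ij}\notin X_k$ for $k<i$ and $x_{ij}\notin Y_l$ for $l<j$. Grids whose sets come from a fixed uniformly definable family have bounded size. Otherwise Ramsey's theorem and compactness give an infinite grid with mutually indiscernible parameter sequences, and neither is indiscernible over $x_{22}$.

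**(2.3)** For each uniformly definable family there is $N$ such that, for any nonempty members $X,Y$, either $N$ translates of $Y-Y$ cover $X$, or $N$ translates of $X-X$ cover $Y$.

Indeed, otherwise choose $a_i\in X$ with the sets $a_i+Y$ pairwise disjoint, and $b_j\in Y$ with the sets $b_j+X$ pairwise disjoint. The points $a_i+b_j$ form a grid. For subgroups, the statement says that $[H:H\cap H']\le N$ or $[H':H\cap H']\le N$.

**(2.4)** For every definable abelian group $E$, there is a global type on $E^{00}$ that is invariant under translation by $E^{00}$ and automorphism-invariant over a small model. This is a translate of an f-generic type in the sense of [HP, §5]; see also [S2, §8.2].

**(2.5)** Let $U\subseteq A$ be definable and symmetric, with $0\in U$, and suppose finitely many translates of $U$ cover $U+U$. Then $\langle U\rangle$ has a type-definable subgroup $K$ of bounded index [MW].

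The hypothesis needed in [MW] is an invariant finitely additive measure giving $U$ measure one. Such a measure exists because abelian groups are supramenable [R]. With the logic topology, $\langle U\rangle/K$ is locally compact [HPP, §7] and compactly generated. It is therefore isomorphic to $\mathbb R^n\times\mathbb Z^k\times C$ with $C$ compact.

## 3. Definable sets have locally compact models

**Lemma 3.1.** *Let $X\subseteq A$ be nonempty and definable over a small model $M$. Every $M$-indiscernible sequence in $\langle X\rangle$ lies in a translate of $X$. Consequently, every definable subset of $\langle X\rangle$ is covered by finitely many translates of $X-X$.*

*Proof.* Say that a sequence *fits* if it lies in a translate of $X$. By compactness this depends only on the types over $M$ of its finite subsequences.

We claim that if $(a_i,b_i)_{i\in\mathbb Q}$ is $M$-indiscernible and both $(a_i)$ and $(b_i)$ fit, then $(-a_i-b_i)$ fits. After extracting a sequence indiscernible over the two translating elements and subtracting them, we may assume $a_i,b_i\in X$.

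By NIP there is $r$ such that membership in a translate of $X$ changes at most $r$ times along any $M$-indiscernible sequence. Fix $k\ge1$ and $m>k^2r+2$. For each $j\in\mathbb N$ choose $k$ increasing indices in the interval $(j,j+1)$, and call the corresponding terms $(a_{j,t},b_{j,t})$ for $1\le t\le k$. Put $u_{j,t}=a_{j,t}$ for odd $j$ and $u_{j,t}=b_{j,t}$ for even $j$. Let
$$x=\sum_{j=0}^{2m}u_{j,1}.$$

The blocks indexed by $(j,j+1)$, for $0\le j\le 2m$, are mutually indiscernible. By (2.1), all but one of them, say the $j_0$-th, are mutually indiscernible over $Mx$. Since $u_{j_0,1}\in X$, we get
$$w_\tau:=x-\sum_{j\ne j_0}u_{j,\tau(j)}\in X \tag{1}$$
for every function $\tau$ with values in $\{1,\dots,k\}$.

Let $O$ be the set of odd $j\le2m$ with $|j-j_0|>1$, so that $|O|>k^2r$. From now on take $\tau\in\{1,\dots,k\}^O$, extended by $1$ outside $O$. By (1), the condition
$$w_\tau+b_{j,1}-b_{j,t}\in X \tag{2}$$
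holds for all even $j\le 2m$ other than $j_0$. The sequence $(b_{j,1}-b_{j,t})_j$ is indiscernible. So, for fixed $\tau$ and $t$, condition (2) fails for at most $r$ elements $j\in O$.

Call $(\tau,j)$ *bad* if $j\in O$ and (2) fails for some $t$. There are at most $rk^{|O|+1}$ bad pairs. The cube $\{1,\dots,k\}^O$ has $|O|k^{|O|-1}$ axis-parallel lines, which is more. Hence there are $j\in O$ and $\tau_1,\dots,\tau_k$, agreeing outside $j$ and with $\tau_t(j)=t$, such that no $(\tau_t,j)$ is bad. Then
$$(w_{\tau_1}+a_{j,1}+b_{j,1})-(a_{j,t}+b_{j,t})=w_{\tau_t}+b_{j,1}-b_{j,t}\in X$$
for all $t\le k$. As $k$ was arbitrary, the claim follows.

Constant sequences fit. The claim therefore shows that fitting is preserved by negation and by sums of jointly indiscernible sequences. After extraction, an indiscernible sequence in $\langle X\rangle$ is a signed sum of finitely many jointly indiscernible sequences in $X$. So it fits.

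Finally, suppose a definable $D\subseteq\langle X\rangle$ is not covered by finitely many translates of $X-X$. Then $D$ contains an $M$-indiscernible sequence whose pairwise differences avoid $X-X$. Such a sequence does not fit, a contradiction. ∎

**Definition 3.2.** A *scale of dimension $n$* is a surjective homomorphism
$$\pi=(h,c):L\longrightarrow\mathbb R^n\times C,$$
where $L\le A$ is ind-definable and $C$ is a small compact group, with the following properties.

- Definable subsets of $L$ have compact image.
- If $W\subseteq O$ with $W$ compact and $O$ open, then $\pi^{-1}(W)\subseteq D\subseteq\pi^{-1}(O)$ for some definable $D$.
- The kernel $K=\ker\pi$ is type-definable and carries a global type $q$ invariant under translation by $K$.

We write $B=\ker h$. Preimages of open sets are ind-definable. If $n=0$, then $L$ is definable. The existence of $q$ implies that $K$ has no proper relatively definable subgroup of finite index.

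**Proposition 3.3.** *For every nonempty definable $X\subseteq A$ there is a scale such that $L\le\langle X\rangle$ and finitely many cosets of $L$ cover $X$. The set $X-X$ is commensurable with every definable $D$ satisfying $K\subseteq D\subseteq L$.*

We call this a *scale of $X$*.

*Proof.* By Lemma 3.1, (2.5) applies to $U=X-X$ and gives
$$\langle U\rangle/K\cong\mathbb R^n\times\mathbb Z^k\times C.$$

To obtain $q$ we pass to a quotient by a lattice, as in [EP]. Let $\Lambda\le\langle U\rangle$ be generated by lifts of the standard basis of $\mathbb Z^n\times\mathbb Z^k$. Then $\Lambda\cap K=0$, and $\Lambda$ meets each definable subset of $\langle U\rangle$ in a finite set. Also $\langle U\rangle=D_0+\Lambda$ for some definable $D_0\supseteq K$. Thus $E=\langle U\rangle/\Lambda$ is an interpretable group, and $K$ embeds in $E$ as a type-definable subgroup of bounded index.

Replace $K$ by the preimage of $E^{00}$ in $K$. By (2.4), it now carries the required type $q$. Decompose the new quotient $\langle U\rangle/K$ as in (2.5), and let $L$ be the preimage of $\mathbb R^n\times\{0\}\times C$. The first two conditions of Definition 3.2 are the usual properties of the logic topology. The image of $U$ is compact, so finitely many cosets of $L$ cover $U$, and hence $X$.

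A small number of cosets of $K$ cover $U$, so by compactness finitely many translates of $D$ do. The reverse covering is given by Lemma 3.1. ∎

## 4. Singularities

Fix a scale. For definable $P\subseteq A$, let $\partial P$ be the union of the cosets of $K$ that meet both $P$ and its complement. Put
$$P^*=\{a\in A:q(y)\vdash a+y\in P\}.$$
This set is $K$-invariant and agrees with $P$ outside $\partial P$. The operation $P\mapsto P^*$ commutes with translations and complements.

**Lemma 4.1.** *For definable $P,Q\subseteq A$ there is a finite bound, independent of the scale, on the number of cosets of $\operatorname{Stab}(Q^*)$ that meet $\partial P$.*

*Proof.* Each coset of $K$ in $\partial P$ meets $P\triangle P^*$, and $K\le\operatorname{Stab}(Q^*)$. By symmetry between $P$ and its complement, it suffices to bound the number of cosets that meet $P\setminus P^*$.

Take $2^m$ points of $P\setminus P^*$ in distinct cosets. Any two are separated by a translate of $Q^*$. Repeatedly split the current set of points by such a translate, select a point from the smaller part, and keep the larger part. This gives points $a_1,\dots,a_m$ and sets $X_1,\dots,X_m$, each a translate of $Q$ or of its complement, with
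$$a_i\in X_i^*,\qquad a_i\notin X_k^*\quad(k<i).$$

Choose $y_1,\dots,y_m$ successively, each realizing $q$ over all these data and its predecessors. Put $x_{ij}=a_i+y_j$ and $Y_j=P+y_j$. Then $x_{ij}\in X_k$ if and only if $a_i\in X_k^*$, and $x_{ij}\in Y_j$. For $l<j$, the element $y_j-y_l$ realizes $q$ over the original data. Since $a_i\notin P^*$, it follows that $x_{ij}\notin Y_l$.

We have built an $m$-grid from a family depending only on $P$ and $Q$. Now apply (2.2). ∎

A coset of $B$ is *singular* for $P$ if it meets $\partial P$.

**Lemma 4.2.** *Every scale has dimension at most one. At a one-dimensional scale, each definable $P\subseteq A$ has finitely many singular cosets. If $a\in A$ and $J\subseteq\mathbb R$ is an interval such that $a+h^{-1}(J)$ contains no singular coset, then*
$$(P-a)\cap h^{-1}(J)=\pi^{-1}(J\times W) \tag{3}$$
*for some clopen $W\subseteq C$.*

*Proof.* Suppose $n\ge1$. Choose a definable $Q\subseteq L$ containing $\{x:|h(x)|\le1\}$. Then $Q^*$ is a nonempty subset of $L$ on which $h$ is bounded, so $\operatorname{Stab}(Q^*)\le B$. By Lemma 4.1, $P$ has finitely many singular cosets.

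The images under $\pi$ of $(P-a)\cap L$ and of its complement in $L$ are closed. They cover $\mathbb R^n\times C$ and intersect only above a finite set $\Phi\subseteq\mathbb R^n$, corresponding to the singular cosets in $a+L$. Thus both images are relatively clopen above $\mathbb R^n\setminus\Phi$. This gives (3) for every connected $J\subseteq\mathbb R^n\setminus\Phi$.

If $n\ge2$, then $\mathbb R^n\setminus\Phi$ is connected. But (3) fails for this $J$ when $P=Q$ and $a=0$. Hence $n=1$. ∎

Now let $n=1$, and call $W$ in (3) the *pattern* of $P-a$ over $J$. Being clopen, it is a union of cosets of an open subgroup of $C$.

For every $a$, the set $P-a$ has patterns $W_-$ over $(-\delta,0)$ and $W_+$ over $(0,\delta)$, for small $\delta>0$. Moving $a$ within $a+B$ translates both patterns by the same element. We call $a+B$ a *jump* of $P$ if $W_-\ne W_+$. Every jump is singular. The set $Q$ in the last proof has a jump.

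Let $\beta_\pi(P)$ be the number of cosets of $\sqrt B$ that meet $\partial P$.

**Lemma 4.3.** *For fixed $P$, the numbers $\beta_\pi(P)$ are bounded as $\pi$ ranges over the one-dimensional scales at which $P$ has a jump.*

*Proof.* If $P^*+g=P^*$, then $P+g$ and $P$ agree outside finitely many cosets of $B$. So translation by $g$ permutes the finite nonempty set of jumps, and $g\in\sqrt B$. Apply Lemma 4.1 with $Q=P$. ∎

## 5. One-dimensional scales are ordered

Call a one-dimensional scale *orderable* if $L$ has a translation-invariant total preorder such that $\{x:x\ge0\}$ is locally definable and $h(x)>0$ implies $x>0$. Replacing $h$ by $-h$ does not affect orderability.

**Theorem 5.1.** *Every one-dimensional scale is orderable.*

*Proof.* Suppose not, and fix a definable $P$ that has a jump at some non-orderable scale. By Lemma 4.3, among the non-orderable scales at which $P$ has a jump we can choose $\pi$ with $\beta_\pi(P)$ maximal.

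**Step 1: a partial order.** For a singular coset $b+B$, with adjacent patterns $W_\pm$, define
$$P_b=((P-b)\cap B)\ \cup\ \pi^{-1}((-\infty,0)\times W_-)\ \cup\ \pi^{-1}((0,\infty)\times W_+).$$
For small $\delta$, this agrees with a locally definable set on each of the ind-definable regions $h<0$, $|h|<\delta$ and $h>0$. Hence it is locally definable.

The condition $P_b+g\subseteq P_b$ is locally definable in $g\in L$. Indeed, when $|h(g)|\le R$, it suffices to test the inclusion on a fixed definable set containing $\{|h|\le R+1\}$. The stabilizer $H_b$ of $P_b$ in $L$ lies in $B$, because $P_b$ splits a coset of $K$ inside $B$ and none outside $B$. Thus $H_b$ is a definable subgroup of $B$.

Now choose a jump $a+B$ and an open subgroup $C'\le C$ stabilizing both adjacent patterns. After moving $a$ within its coset and possibly reversing $h$, we have $C'\subseteq W_+\setminus W_-$. Put
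$$L'=c^{-1}(C'),\qquad B'=B\cap L',\qquad Y=P_a\cap L'.$$
Then $L'$ has finite index in $L$, and
$$Y=\{x\in L':h(x)>0\}\cup((P-a)\cap B').$$

Define
$$S=\{g\in L':Y+g\subseteq Y\},\qquad I=L'\setminus(S\cup-S).$$
The same test as above shows that $S$ is a locally definable submonoid. It contains every $g\in L'$ with $h(g)>0$ and none with $h(g)<0$. So $I$ is a definable subset of $B'$.

**Step 2: $I$ is not covered by finitely many cosets of a definable subgroup of $B$.** Suppose $m$ cosets of such a subgroup $H$ cover $I$. For $g\in L'$, either one of $g,2g,\dots,(m+1)g$ lies outside $I$, or two of them are congruent modulo $H$. In both cases
$$(m+1)!\,g\in(S+H)\cup-(S+H).$$
The set $S+H$ is a locally definable submonoid of $L$ on which $h\ge0$. Therefore
$$g\ge0\iff [L:L']\,(m+1)!\,g\in S+H$$
makes $\pi$ orderable, a contradiction.

In particular $I\ne\emptyset$. Let $\pi_1=(h_1,c_1)$ be a scale of $I$, with associated groups $L_1,C_1,K_1,B_1$. Then
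$$L_1\le\langle I\rangle\le B'.$$
By what we just proved, $L_1$ is not definable, so $\pi_1$ is one-dimensional. By compactness, finitely many translates of a definable subset of $L_1$ cover $I$. Consequently
$$h_1\text{ is bounded on }(I-g)\cap L_1\text{ for every }g. \tag{4}$$

Write $\partial_1$ for the operation $\partial$ at the scale $\pi_1$.

**Step 3: every singular coset $b+B$ of $P$ meets $\partial_1P$.** Otherwise $K_1$ stabilizes $(P-b)\cap B$. Since $K_1$ has no proper relatively definable subgroup of finite index, $c(K_1)$ lies in every open subgroup of $C$. So $K_1$ also stabilizes both adjacent patterns, and $K_1\le H_b$.

A small number of cosets of $K_1$ cover $I$. Hence finitely many cosets of $H_b$ do, contradicting Step 2.

**Step 4: the set $Y$ at the finer scale.** Call a coset of $L_1$ in $L'$ *mixed* if it meets both $Y$ and its complement. Mixed cosets lie in $B'$, where $Y$ agrees with $P-a$. By Lemma 4.2, on a mixed coset $Y$ has patterns $V_{-\infty},V_{+\infty}\subseteq C_1$ far to the left and far to the right.

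By (4), every $g\in L_1$ with $|h_1(g)|$ large lies in $S\cup-S$. Such elements realize every value of $c_1$. So each of $V_{\pm\infty}$ is comparable under inclusion with each of its translates. A clopen set and its translate consist of equally many cosets of an open subgroup, so comparability forces equality. Thus each of $V_{\pm\infty}$ is $\emptyset$ or $C_1$.

Choose $e\in S\cap L_1$ with $h_1(e)\ne0$, and orient $h_1$ so that $h_1(e)>0$. Since $Y+e\subseteq Y$, every mixed coset has
$$V_{-\infty}=\emptyset,\qquad V_{+\infty}=C_1. \tag{5}$$
In particular, each mixed coset contains a $\pi_1$-jump of $P-a$. So there are only finitely many mixed cosets, say $d_1+L_1,\dots,d_s+L_1$.

The inclusion $Y+g\subseteq Y$ can be tested one coset $E$ of $L_1$ at a time, by asking whether
$$(Y\cap E)+g\subseteq Y\cap(E+g). \tag{6}$$
If $E$ or $E+g$ is not mixed, the answer depends only on $g+L_1$. By (4), $I$ contains no whole coset of $L_1$. Therefore, for $g\in L'$,
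$$g\notin\bigcup_{i,j}(d_i-d_j+L_1)\quad\Longrightarrow\quad g+L_1\subseteq S\ \text{ or }\ g+L_1\subseteq-S. \tag{7}$$

As $I\ne\emptyset$, this gives $s\ge1$. So $P$ has a jump at $\pi_1$. Applying (5) to a mixed coset also gives
$$h_1\ge0\quad\text{on }S\cap L_1. \tag{8}$$

**Step 5: $\beta_{\pi_1}(P)>\beta_\pi(P)$.** We have $\sqrt{B_1}\le\sqrt B$. By Step 3, it suffices to show that $B'\cap\partial_1(P-a)$ meets at least two cosets of $\sqrt{B_1}$.

Suppose it meets only one. Since $\sqrt{B_1}\cap L_1=B_1$, each mixed coset contains exactly one $\pi_1$-singular coset of $P-a$. Choose $d_i$ in that coset. Then $d_i-d_j\in\sqrt{B_1}$, and (5) gives
$$\{x\in L_1:h_1(x)>0\}\subseteq(Y-d_i)\cap L_1\subseteq\{x\in L_1:h_1(x)\ge0\}.$$
Extend $h_1$ to a homomorphism $\sqrt{L_1}\to\mathbb R$. Its kernel is $\sqrt{B_1}$.

Let $g\in I$. By (7), $g\in\sqrt{L_1}$. Consider $g'\in g+L_1$. When both cosets in the test (6) for $g'$ are mixed, the test succeeds if $h_1(g')>0$ and fails if $h_1(g')<0$. All other tests are independent of $g'$.

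So, for $h_1(g')\ne0$, whether $g'\in S$ depends only on the sign of $h_1(g')$. The same holds for whether $-g'\in S$. If $h_1(g)\ne0$, then $I$ contains an unbounded half of $g+L_1$, contradicting (4).

Hence $I\subseteq\sqrt{B_1}$. This is impossible, because $L_1\le\langle I\rangle$ and $h_1(L_1)=\mathbb R$.

**Step 6: combining the orders.** By Steps 4 and 5 and the maximality of $\beta_\pi(P)$, the scale $\pi_1$ is orderable. Let $L_1^+$ be its set of strictly positive elements, and let $N_1$ be its subgroup of elements equivalent to $0$. In this step, all roots $\sqrt{\ \cdot\ }$ are taken inside $L$.

Put
$$D=\{g\in L':g+L_1\subseteq S\}.$$
Then $D\subseteq S$, $D+S\subseteq D$ and $D+L_1=D$. By (8), $0\notin D$.

If $g\in L\setminus\sqrt{L_1}$, its multiples lie in distinct cosets of $L_1$. By (7), some positive multiple lies in $D\cup-D$. Thus $\sqrt D$ is the strictly positive cone of a total order on $L/\sqrt{L_1}$.

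Combine this order lexicographically with the preorder on $\sqrt{L_1}$ induced from $L_1$. We obtain a translation-invariant total preorder on $L$. Its elements equivalent to $0$ form $\sqrt{N_1}$, and its strictly positive cone is
$$\Pi=\sqrt D\cup\sqrt{L_1^+}.$$
Since $L_1\le B'$, every $g\in L'$ with $h(g)>0$ lies in $D$. So $h(g)>0$ implies $g\in\Pi$ for all $g\in L$.

It remains to prove local definability. We claim that
$$\Pi=\sqrt{S+e}\cup\sqrt{L_1^+}.$$
Clearly $D\subseteq S+e$. Conversely, let $g\in S+e$, so in particular $g\in S$. If $g\in\sqrt{L_1}$, then (8) gives $h_1(mg)\ge mh_1(e)>0$ for a suitable $m\ge1$, so $g\in\Pi$. If $g\notin\sqrt{L_1}$ and $g\notin\Pi$, then $-mg\in D$ for some $m\ge1$. This gives $0\in D+S\subseteq D$, which is false. The claim follows.

Now $\Pi$, $-\Pi$ and $\sqrt{N_1}$ are ind-definable and partition $L$. They are therefore locally definable. So $\pi$ is orderable, a contradiction. ∎

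**Proof of Theorem A.** Take a scale of $X$. If it has dimension zero, then $X-X$ is commensurable with the definable subgroup $L$.

Otherwise order $L$ by Theorem 5.1. Each interval is locally definable and has bounded image under $h$, so it is definable. If $h(a)>0$, then $[-a,a]$ contains $K$, and it is long because $[0,0]\le B$. By Proposition 3.3 it is commensurable with $X-X$. ∎

## 6. The trichotomy

For definable subgroups $H,H'\le A$ put
$$\rho(H,H')=\frac{[H:H\cap H']}{[H':H\cap H']}\in\mathbb Q_{\ge0}\cup\{\infty\}.$$
This is well defined by (2.3). We have $\rho(H,H'')=\rho(H,H')\rho(H',H'')$ whenever both factors are finite.

The next lemma adapts [Cl, Lemma 3.1].

**Lemma 6.1.** *For every $\emptyset$-definable family $(H_b)$ of subgroups of $A$, there is a $\emptyset$-definable chain $(\widehat H_b)$ with $\widehat H_b\le H_b$ of uniformly bounded finite index. Hence, if $A$ has no infinite uniformly definable chain of subgroups, then:*

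(†) *Every definable subgroup of $A$ has a $\emptyset$-definable subgroup of finite index.*

*Proof.* Put $b\le b'$ if $\rho(H_b,H_{b'})\le1$. This is a total preorder. By (2.3) it is definable, and $b\le b'$ implies $[H_b:H_b\cap H_{b'}]\le N$ for a fixed $N$.

The groups $\widehat H_b=\bigcap_{b'\ge b}H_{b'}$ form a chain. By the Baldwin–Saxl theorem [S2, Theorem 2.13], there is $k$ such that each finite intersection of members of the family is an intersection of at most $k$ of them. So $[H_b:\widehat H_b]\le N^k$.

If the chain is finite, each of its members is $\emptyset$-definable. ∎

**Proposition 6.2.** *Suppose $A$ satisfies (†) and has no one-dimensional scale. Then every definable subset of $A$ is a finite Boolean combination of cosets of $\emptyset$-definable subgroups.*

*Proof.* Let $\mathcal H$ be the small set of $\emptyset$-definable subgroups. By Proposition 3.3 and (†), every nonempty definable $X$ is covered by finitely many cosets of some $H_X\in\mathcal H$ with $H_X\le\langle X\rangle$.

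It suffices to show that two global types $p,p'$ containing the same cosets of members of $\mathcal H$ are equal. Suppose instead that $P\in p$ and $P\notin p'$. Let $\mathcal H_p$ consist of the $H\in\mathcal H$ that have a coset in $p$. These groups are infinite, since otherwise $p$ would be realized and equal to $p'$. After a translation, both types concentrate on $J=\bigcap\mathcal H_p$. Put
$$\Delta_g=P\triangle(P-g).$$

Fix $H\in\mathcal H_p$. Call a set *$H$-thin* if it is covered by finitely many cosets of a member of $\mathcal H$ that is an infinite-index subgroup of $H$. By (2.3), these sets form a translation-invariant ideal. So
$$\Sigma=\{g\in H:\Delta_g\text{ is }H\text{-thin}\}$$
is an ind-definable subgroup.

We show that $H^{00}\le\Sigma$. Suppose $g\in H^{00}$ and $\Delta_g$ is not $H$-thin. By (2.3), $H\cap H_{\Delta_g}$ has finite index in $H$. So $H^{00}\le\langle\Delta_g\rangle$.

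Let $q$ be the type on $H^{00}$ given by (2.4), and let $(y_i)$ be a Morley sequence of $q$ over a model containing all the data. By Lemma 3.1 there is $w$ with $w+y_i\in\Delta_g$ for all $i$. We can therefore choose $y_i'\in\{y_i,y_i+g\}$ so that $w+y_i'\in P$ exactly when $i$ is even. Since $q+g=q$, the sequence $(y_i')$ is again a Morley sequence. This contradicts NIP.

Thus $\Sigma$ has bounded index in $H$. By compactness it is definable and has finite index. By (†) it contains a member of $\mathcal H_p$, and hence it contains $J$.

We have shown that for $g\in J$, the set $\Delta_g$ is $H$-thin for every $H\in\mathcal H_p$. An $H$-thin set generates a group covered by countably many cosets of a definable infinite-index subgroup of $H$, and by saturation such a group cannot contain $H$. Therefore $H_{\Delta_g}\notin\mathcal H_p$ whenever $g\in J$ and $\Delta_g\ne\emptyset$.

By compactness and (2.3), there are now $H_1\in\mathcal H\setminus\mathcal H_p$ and $m$ such that, for every $g\in J$, the set $\Delta_g$ is covered by $m$ cosets of $H_1$.

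Neither $p$ nor $p'$ contains a coset of $H_1$. Using $p'$, choose $x_0,\dots,x_m\in J\setminus P$ in distinct cosets of $H_1$. Let $g\in J$ realize $p$ over these elements and the parameters of $P$. Then $g\in P$ and $g\notin\Delta_{x_i}$, so $g+x_i\in P$ for all $i$. Hence all the $x_i$ lie in $\Delta_g$, contradicting the choice of $m$. ∎

**Proof of Theorem B.** By [St, Wag], $G$ is virtually nilpotent. Its Fitting subgroup is therefore of finite index and nilpotent, say of class $c$. It is $\emptyset$-definable, being the set of $g$ such that all commutators of length $c+1$ in conjugates of $g$ vanish. Its upper central series gives a $\emptyset$-definable normal series
$$1=G_0\le G_1\le\dots\le G_c\le G_{c+1}=G$$
whose factors are finite, or abelian of dp-rank at most one.

Suppose (2) and (3) fail. By Lemma 6.1 and Theorem 5.1, Proposition 6.2 applies to each abelian factor. Let $\lambda=\lambda^{|T|}$ be infinite. A type in an abelian factor over a model is determined by choosing at most one coset of each $\emptyset$-definable subgroup. So every factor has at most $\lambda$ types over any set of size $\lambda$.

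This bound passes from $G_i$ to $G_{i+1}$. For each type in the quotient, choose a lift $b$ of one realization. Every type in $G_{i+1}$ is then realized by some $bz$ with $z\in G_i$, and there are at most $\lambda$ types of $z$ over the base and $b$. Hence $G$ is stable. If $G$ is abelian, use the series $1\le G$ instead.

Finally, an infinite linear order is interpreted by the chain in case (2), and by a long interval modulo $[0,0]$ in case (3). ∎

## 7. The integers

**Proof of Theorem C.** Let $\mathcal Z$ be a proper dp-minimal expansion, with monster model $A$. It is unstable by [CP].

Suppose first that $A$ has an infinite uniformly definable chain of subgroups. By elementarity, instances of one formula define infinitely many subgroups of $\mathbb Z$. Lemma 6.1 gives a uniformly definable chain of nonzero subgroups of $\mathbb Z$ with unbounded indices. Add $\mathbb Z$ to this chain. The associated generalized valuation is definable, since $v(x)\le v(y)$ says that every member containing $x$ contains $y$.

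Now suppose there is no such chain. By Theorem B, $A$ has a locally ordered subgroup with a long interval $U=[0,a]$. By (†), every definable subgroup of $A$ is zero or has finite index. So $[0,0]=\{0\}$, and
$$U-U\subseteq U\cup-U,\qquad U\cap-U=\{0\},\qquad (U+U)\cap(U-U)\subseteq U. \tag{9}$$

Assume that cases (1) and (2) of the theorem both fail. By (Z1) and elementarity, we may replace $U$ by an infinite set defined over $\mathbb Z$ and satisfying (9). By (Z2), finitely many translates of $U$ cover $A$. One of them belongs to the $A^{00}$-invariant type from (2.4), so $A^{00}\subseteq U-U$.

By (Z3), $A^{00}=A^0=\bigcap_{m\ge1}mA$. Compactness gives $m\mathbb Z\subseteq U-U$ for some $m\ge1$. Now (9) forces $U\cap m\mathbb Z$ to be $m\mathbb N$ or $-m\mathbb N$. Thus $<$ is definable, contradicting (Z1).

For exclusivity, fix $N$. Consider $N$ disjoint nondegenerate arcs for $C_\alpha$, $N$ distinct cosets of one ball of $v$, and $N$ disjoint sufficiently long intervals for $<$. By equidistribution of irrational rotations, each set in one collection meets every set in the other two. So any two of the three cases together give arbitrarily large grids, contradicting (2.2). ∎

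A proper expansion of $(\mathbb Z,+)$ is *minimal* if there is no strictly intermediate structure. Clausen conjectured that a distal expansion $(\mathbb Z,+,v)$ is minimal only if $[B_i:B_{i+1}]$ is eventually equal to a fixed prime [Cl, Conjecture 5.6]. Let $v_6$ be given by $B_i=6^i\mathbb Z$. The structure $(\mathbb Z,+,v_6)$ is dp-minimal and distal by [Cl, Theorem 5.1].

**Corollary 7.1.** *The expansion $(\mathbb Z,+,v_6)$ is minimal. Hence Clausen's conjecture is false.*

*Proof.* Let $\mathcal R$ be a reduct that properly expands $(\mathbb Z,+)$. By Theorem C, including exclusivity, $\mathcal R$ defines a generalized valuation. Write its balls as $m_j\mathbb Z$ with $m_j>0$.

Apply (2.3), with constant $N$, to the groups $m_j\mathbb Z$ and $6^i\mathbb Z$. Given $j$, choose the least $i$ with $6^i/\gcd(m_j,6^i)>N$. This quotient is at most $6N$, and $m_j/\gcd(m_j,6^i)\le N$. Hence $M=\{m_j:j\ge0\}$ lies in finitely many sets $r6^{\mathbb N}$ with $r\in\mathbb Q$.

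The set $M$ is definable in base-6 Büchi arithmetic. By the Büchi–Bruyère theorem [BHMV], sets definable there are recognized by finite automata in base 6. So each set $\{i:r6^i\in M\}$ is eventually periodic. It follows that $m_{j+k}=6^tm_j$ for some $k,t\ge1$ and all large $j$.

The ratios $m_{j+1}/m_j$ therefore have a least eventual period $\ell$, which divides $k$. Their product $s$ over one period satisfies $s^{k/\ell}=6^t$, so $s=6^u$ for some $u\ge1$.

For large $j$, the next $\ell$ ratios determine $j$ modulo $\ell$. These ratios take finitely many values and can be recognized definably in $\mathcal R$. So $\mathcal R$ uniformly defines a family $\{m6^{ui}\mathbb Z:i\ge0\}$. Dividing by $m$ and multiplying by $1,6,\dots,6^{u-1}$ defines the family $\{6^i\mathbb Z:i\ge0\}$. ∎

## 8. Fields

**Proof of Theorem D.** We may work in a monster model $F$.

Suppose first that $(F,+)$ has an infinite proper definable subgroup $J$. This case is known [EHJ, Proposition 6.20], and we include a short argument.

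For $x\ne0$ put $|x|=\rho(xJ,J)$. Then $|x^n|=|x|^n$. Since $F^\times$ is divisible and finite values of $\rho$ are rational, $|x|\in\{0,1,\infty\}$. By (2.3), the subring
$$\mathcal O=\{x:[xJ:xJ\cap J]<\infty\}$$
is a valuation ring, and the indices occurring in its definition are bounded. So $\mathcal O$ is definable. If $\mathcal O=F$, then Baldwin–Saxl shows that $\bigcap_{x\ne0}xJ$ has finite index in $J$. It would be a nonzero proper ideal of $F$. Hence $\mathcal O$ is nontrivial.

Now suppose every proper definable additive subgroup is finite. Then (†) holds. By Proposition 6.2, strong minimality follows once we exclude one-dimensional scales. In positive characteristic there are none, because $\mathbb R$ is torsion-free.

In characteristic zero, suppose $\pi$ is such a scale, and let $i\in F$ satisfy $i^2=-1$. Choose a definable $D\subseteq L$ containing $\{|h|\le1\}$. Apply (2.3) to $D$ and $iD$. Multiplying by $i$ if necessary, we find a finite $\Phi$ with
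$$iD\subseteq\Phi+(D-D).$$

Since $h(D)$ is infinite, there are $x_1,x_2\in D$ with $h(x_1)\ne h(x_2)$ such that $ix_1$ and $ix_2$ lie in the same translate of $D-D$. Put $x=x_1-x_2$. Then $\mathbb Z[i]x\subseteq L$, and the map $y\mapsto(h(y),h(iy))$ sends $\mathbb Z[i]x$ onto a rank-two lattice in $\mathbb R^2$.

Every such lattice meets the strip $[-1,1]\times\mathbb R$ in an unbounded set. But if $y\in\mathbb Z[i]x$ and $|h(y)|\le1$, then $iy$ lies in $(\Phi+D-D)\cap L$, on which $h$ is bounded. This is a contradiction. ∎
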